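\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\title{On the local lifting property for lattices in products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
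We study Kirchberg's local lifting property for lattices in a product of two locally compact groups.
We show that it fails as soon as both factors contain a discrete non-abelian free subgroup, in particular for every lattice in a semisimple group with at least two non-compact factors.
If both factors contain a free lattice, we also show that Hilbert--Schmidt stability fails, even in its very flexible form.
The main step is a construction of finite models for the action of a product of two free groups on the quotient by the lattice.
We apply this to $\SL_2(\Z[1/p])$ and answer a question of Dogon and Vigdorovich.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\Gamma$ be a countable group and let $C^*(\Gamma)$ be its full $C^*$-algebra.
Following Kirchberg \cite{Kir93}, one says that $\Gamma$ has the \emph{local lifting property} (LLP) if every ucp map from $C^*(\Gamma)$ to a quotient of a unital $C^*$-algebra admits a ucp lift on each finite-dimensional operator subsystem.
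This is closely related to the question whether approximate representations of $\Gamma$ come from genuine ones.

The simplest examples are amenable groups and free groups, which have the LLP, and many further examples are given in \cite{FFW26}.
The first groups without the LLP were found by Thom \cite{Tho10}.
Ioana, Spaas and Wiersma \cite{ISW20} showed that it fails for $\Z^2\rtimes\SL_2(\Z)$, and hence for $\SL_n(\Z)$ with $n\geq3$, since the LLP passes to subgroups.
These arguments rely on (relative) property (T).
Fournier-Facio and Willett raise the problem whether higher rank arithmetic groups always fail the LLP, see the discussion after \cite[Question 1.10]{FFW26}.

Very recently, Ioana \cite{Ioa26}, Roydor \cite{Roy26} and Ma \cite{Ma26} proved that $F_2\times F_2$ fails the LLP.
This takes care of reducible lattices in semisimple groups, but not of an irreducible lattice such as
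\[
\SL_2(\Z[1/p])\subset\SL_2(\R)\times\SL_2(\Q_p)
\qquad\text{or}\qquad
\SL_2(\Z[\sqrt2])\subset\SL_2(\R)\times\SL_2(\R).
\]
These groups do not contain $F_2\times F_2$.
They have the Haagerup property, so they also have no infinite subgroup with relative property (T).
Our first result covers them.

\begin{theorem}[Theorem \ref{thm:llp}]\label{intro:llp}
Let $G_1,G_2$ be locally compact second countable groups, each containing a discrete non-abelian free subgroup.
Then no lattice in $G_1\times G_2$ has the LLP.
\end{theorem}

\begin{remark}
This solves the problem above for every $S$-arithmetic group which is isotropic at two or more places of $S$, see Corollary \ref{cor:arith}.
We do not treat lattices in a single simple group.
\end{remark}

An \emph{asymptotic representation} of $\Gamma$ is a sequence of maps $\pi_n\colon\Gamma\to U(d_n)$ such that $\|\pi_n(gh)-\pi_n(g)\pi_n(h)\|_2\to0$ for all $g,h$.
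We call $\Gamma$ \emph{very flexibly HS-stable} if for every such sequence there are unitary representations $\rho_n$ on Hilbert spaces $\cK_n$ and isometries $v_n\colon\C^{d_n}\to\cK_n$ with
\[
\|v_n^*\rho_n(g)v_n-\pi_n(g)\|_2\to0\qquad\text{for all }g\in\Gamma.
\]
We allow $\cK_n$ to be infinite-dimensional.
If one can arrange $\dim\cK_n/d_n\to1$, then $\Gamma$ is \emph{flexibly HS-stable}.
Flexible HS-stability is known to fail for $\Z^2\rtimes\SL_2(\Z)$ \cite{ISW20} and for $F_2\times F_2$ \cite{Ioa21}.
Dogon and Vigdorovich \cite{DV25} proved that if $\SL_2(\Z[1/p])$ is flexibly HS-stable, then it has a finite central extension which is not hyperlinear.
We show that this hypothesis is never satisfied.

\begin{theorem}[Theorem \ref{thm:stab}]\label{intro:stab}
Assume in addition that $G_1$ and $G_2$ each contain a lattice which is free of finite rank at least two.
Then no lattice in $G_1\times G_2$ is very flexibly HS-stable.
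\end{theorem}

This applies to both groups displayed above and to lattices in products of two regular trees.
It gives a negative answer to \cite[Question 1.4]{DV25}, see Corollary \ref{cor:dv}.

Both theorems follow by inducing approximate representations from a product of free groups $\Lambda\subset G=G_1\times G_2$ to the lattice $\Gamma$.
The induced representations have coefficients in an algebra generated by $L^\infty(G/\Gamma)$ and $\Lambda$, and the difficulty is to approximate this algebra by matrices.
Our main tool does this.
It amounts to soficity of the action in the sense of P\u aunescu \cite{Pau11}.

\begin{theorem}[Theorem \ref{thm:models}]
Let $\Gamma$ be a lattice in $G=G_1\times G_2$, and let $A\subset G_1$ and $B\subset G_2$ be finite.
Then the action of $F(A)\times F(B)$ on $G/\Gamma$ can be approximated by almost commuting permutations of finite sets.
\end{theorem}

Let us explain the construction.
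A finite model for $F(A)$ is a labelled graph.
In order to let $F(B)$ act, each label has to record the values of the process on a ball in the Cayley tree of $F(B)$.
A generator of $F(B)$ moves this ball, and balls in a tree are far from invariant.
We therefore let each edge of the graph forget, with small probability, everything beyond any given edge of the tree.
The coordinates near the boundary of the ball are then remembered only along a subcritical subgraph, and they have a negligible effect on the law of a uniformly random model.
This law is thus almost invariant under $F(B)$.

The count of labelled graphs that we use is the one behind Bowen's $f$-invariant \cite{Bow10}.
Comparing two random models by a first moment bound and concentration is the planting technique of \cite{ACO08}.
The subcriticality condition is analogous to the thinness of square complexes in Wise's work on residual finiteness \cite{Wis02}.
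The way we obtain a contradiction, by dilating a ucp lift to a twisted representation with an almost invariant vector, is that of \cite{ISW20}, with Theorem \ref{thm:gap} in place of property (T).

\subsection{Notation}
\leavevmode
\begin{itemize}
\item We write $F(A)$ for the free group on a set $A$, $|g|$ for word length, and $[n]=\{1,\dots,n\}$.
\item ``ucp'' means unital and completely positive. We identify $\Gamma$ with its image in $C^*(\Gamma)$.
\item We write $\tr$ for the normalized trace on $M_d=M_d(\C)$, $\tau$ for the trace of a tracial von Neumann algebra, and $\|\cdot\|_2$ for the associated norms.
\item We fix a free ultrafilter $\mathcal U$ on $\mathbb N$. A \emph{matrix ultraproduct} is a tracial ultraproduct of matrix algebras along $\mathcal U$. It is a finite factor.
\item Finite sets carry the uniform measure unless another one is specified. The distance between two measures is the $L^1$-norm of their difference.
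\item Graphs may have loops and multiple edges, and $b_1$ denotes the first Betti number.
\end{itemize}

\section{Spectral preparations}
In this section $A$ and $B$ have two elements each.
We construct almost commuting representations of $F(A)$ and $F(B)$ which stay a definite distance away from all representations of $F(A)\times F(B)$.
The resulting failure of the LLP for $F_2\times F_2$ is due to \cite{Ioa26,Roy26,Ma26}.
We give a direct proof of the quantitative form that we need.

\begin{lemma}\label{lem:poly}
Let $\delta=10^{-3}$ and $N\geq1$.
There is a polynomial $f(x)=\sum_{(1-\delta)N\leq n\leq N}c_nx^n$ with $\sum|c_n|\leq e^{0.009N}$, such that $0\leq f(x)\leq1$ and $1-f(x)\leq(1-x)/\delta$ on $[0,1]$.
\end{lemma}
\begin{proof}
Take $f(x)=\sum_{j\leq\delta N}\binom Nj x^{N-j}(1-x)^j$.
This is the probability that a binomial variable with parameters $(N,1-x)$ is at most $\delta N$, so the bound on $1-f$ is Markov's inequality.
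Moreover
\[
\sum|c_n|\leq\sum_{j\leq\delta N}\binom Nj2^j\leq(2/\delta)^{\delta N}(1+\delta)^N\leq(2e/\delta)^{\delta N}\leq e^{0.009N}.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:gap}
For every integer $\ell\geq5$ there is a homomorphism $\sigma_\ell\colon F(A)*F(B)\to U(d_\ell)$ with the following properties.
\begin{enumerate}
\item For $a\in A$ and $b\in B$ we have $\|\sigma_\ell(a)\sigma_\ell(b)-\sigma_\ell(b)\sigma_\ell(a)\|\leq2\pi/\ell$.
\item Let $\cK$ be a Hilbert space with a unitary representation $\rho$ of $F(A)\times F(B)$ and a commuting right action of the $C^*$-algebra $M_{d_\ell}$.
Let $\xi\in\cK$ satisfy $\langle\xi x,\xi\rangle=\tr(x)$ for all $x\in M_{d_\ell}$.
Then $\|\rho(s)\xi-\xi\sigma_\ell(s)\|>1/64$ for some $s\in A\sqcup B$.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $\zeta=e^{2\pi i/\ell}$ and $\kappa=(2+\sqrt3)/4$, so that $\log\kappa<-0.069$.
Choose $N\geq100$ with
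\begin{equation}\label{eq:N}
4\cdot3^{N^{2/3}}\kappa^{1.998N}+\cos(2\pi/\ell)^{N^{4/3}}\leq e^{-0.12N}.
\end{equation}
Choose finite quotients $Q_A$ of $F(A)$ and $Q_B$ of $F(B)$ whose Cayley graphs, with oriented edges $p\to sp$, have girth greater than $2N$.
Let $E_A,E_B$ be their edge sets.
For $g\in F(A)$ and $p\in Q_A$, let $[g]_p\in\Z^{E_A}$ be the $1$-chain of the path from $p$ to $gp$ spelled by $g$.
Define $[h]_q\in\Z^{E_B}$ in the same way.
We regard $\epsilon\in\{\pm1\}^{E_A\times E_B}$ as a bilinear form on chains.
On the space with orthonormal basis $|p,q,\epsilon,k\rangle$, where $k\in(\Z/\ell)^{E_A}$, define $\sigma=\sigma_\ell$ by
\[
\sigma(g)|p,q,\epsilon,k\rangle=|gp,q,\epsilon,k+[g]_p\rangle,
\qquad
\sigma(h)|p,q,\epsilon,k\rangle=\zeta^{\epsilon(k,[h]_q)}|p,hq,\epsilon,k\rangle
\]
for $g\in F(A)$ and $h\in F(B)$.
Then $\sigma(h)\sigma(g)=\sigma(g)\sigma(h)D_{g,h}$, where $D_{g,h}$ is diagonal with entries $\zeta^{\epsilon([g]_p,[h]_q)}$.
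This gives (1).
If $|g|\leq2N$ and $|h|,|h'|\leq N$, the chains $[g]_p$ and $[h]_q-[h']_q$ have respectively $|g|$ and $|hh'^{-1}|$ non-zero coefficients, all equal to $\pm1$.
Averaging over $\epsilon$, we get
\begin{equation}\label{eq:area}
\tr(D_{g,h}D_{g,h'}^*)=\cos(2\pi/\ell)^{|g|\,|hh'^{-1}|}.
\end{equation}

For (2), let $F(A)*F(B)$ act on $\cK$ by $U_w\eta=\rho(w)\eta\,\sigma(w)^*$.
The commutation relation gives $U_h^*U_gU_h\eta=U_g(\eta D_{g,h})$.
Put $T_A=\frac12+\frac18\sum_{a\in A}(U_a+U_a^*)$ and define $T_B$ likewise.
These are positive contractions.
Let $0.999N\leq n,n'\leq N$.
Let $g$ be the position of the corresponding lazy random walk on $F(A)$ after $2n$ steps, and let $h,h'$ be positions of the walk on $F(B)$ after $n'$ steps, all independent.
By convexity,
\[
\|T_A^nT_B^{n'}\xi\|^2\leq\E_h\|T_A^nU_h\xi\|^2
=\E_g\langle U_g(\xi\,\E_hD_{g,h}),\xi\rangle
\leq\E_g\|\E_hD_{g,h}\|_2 .
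\]
By Cauchy--Schwarz and \eqref{eq:area}, it follows that
\[
\|T_A^nT_B^{n'}\xi\|^4\leq\E\cos(2\pi/\ell)^{|g|\,|hh'^{-1}|}.
\]
The lazy walk has norm $\kappa$ in the regular representation of $F_2$ \cite{Kes59}.
So each of $g$ and $hh'^{-1}$ takes any given value with probability at most $\kappa^{1.998N}$.
A ball of radius $N^{2/3}$ has at most $2\cdot3^{N^{2/3}}$ elements, so the expectation is bounded by the left hand side of \eqref{eq:N}.
Thus $\|T_A^nT_B^{n'}\xi\|\leq e^{-0.03N}$, and with $f$ as in Lemma \ref{lem:poly},
\[
\|f(T_A)f(T_B)\xi\|\leq e^{0.018N-0.03N}<1/2 .
\]
Now suppose that $\|U_s\xi-\xi\|\leq t$ for all $s\in A\sqcup B$.
Then $\langle(1-T_A)\xi,\xi\rangle\leq t^2/4$, so
\[
\|\xi-f(T_A)\xi\|^2\leq\langle(1-f(T_A))\xi,\xi\rangle\leq250t^2 ,
\]
and the same holds for $T_B$.
Hence $1/2<\|\xi-f(T_A)f(T_B)\xi\|\leq32t$.
\end{proof}

\section{Combinatorial preparations}
From now on $A$ and $B$ are arbitrary non-empty finite sets.
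We will assemble labelled squares into a finite complex, assuming that the two sides at each corner are nearly independent.

A \emph{square} with labels in a set $X$ is a tuple $(x_{00},x_{10},x_{01},x_{11})\in X^4$.
Its horizontal sides are the pairs $(x_{0j},x_{1j})$ and its vertical sides are the pairs $(x_{i0},x_{i1})$.
Its \emph{corner} at $(i,j)$ is the triple formed by $x_{ij}$ and its two neighbours.

\begin{definition}\label{def:system}
An \emph{$\eta$-square system} consists of the following data, where all measures take rational values:
\begin{enumerate}
\item a finite set $X$ with a probability measure $\pi$ of full support;
\item for $s\in A\sqcup B$, a probability measure $\mu_s$ on $X^2$ with both marginals equal to $\pi$;
\item for $a\in A$ and $b\in B$, a positive measure $\theta_{ab}$ on $X^4$ of total mass at least $1-\eta$.
\end{enumerate}
We require that for some $r<1$ and all $a,b,i,j$, the marginal of $\theta_{ab}$ on the corner at $(i,j)$ is at most $r\,\iota^{ij}_{ab}$, where
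\[
\iota^{ij}_{ab}=\mu_a(x_{0j},x_{1j})\,\mu_b(x_{i0},x_{i1})/\pi(x_{ij}).
\]
\end{definition}

This section is devoted to the following theorem.

\begin{theorem}\label{thm:assemble}
Given an $\eta$-square system with $\eta>0$, there are a finite set $V$, a map $x\colon V\to X$ and an action of $F(A)*F(B)$ on $V$ such that for a random $v\in V$:
\begin{enumerate}
\item the law of $(x(v),x(sv))$ is within $\eta$ of $\mu_s$, for each $s\in A\sqcup B$;
\item we have $abv=bav$ with probability at least $1-2\eta$, for each $a\in A$ and $b\in B$.
\end{enumerate}
\end{theorem}

Let $T$ be the tree with vertex set $F(B)$ and edges $\{u,ub\}$ for $b\in B$.
The group $F(B)$ acts on it by left translations.
Fix $a\in A$.
To an ordered pair $(u,v)$ of adjacent vertices we attach
\begin{align*}
K(x,y)&=\frac{\mu_b(x,y)}{\pi(x)},&
\Theta_{x,x'}(y,y')&=\frac{\theta_{ab}(x,x',y,y')}{\mu_a(x,x')}&&\text{if }v=ub,\\
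K(x,y)&=\frac{\mu_b(y,x)}{\pi(x)},&
\Theta_{x,x'}(y,y')&=\frac{\theta_{ab}(y,y',x,x')}{\mu_a(x,x')}&&\text{if }v=ub^{-1},
\end{align*}
where $\Theta_{x,x'}$ is defined when $\mu_a(x,x')>0$.
By Definition \ref{def:system}, $\Theta_{x,x'}$ is supported on pairs with $\mu_a(y,y')>0$, and its two marginals are bounded by $rK(x,\cdot)$ and $rK(x',\cdot)$.
Let $\Theta'_{x,x'}$ be the product measure for which
\[
J_{x,x'}=\Theta_{x,x'}+\Theta'_{x,x'}
\]
has marginals exactly $K(x,\cdot)$ and $K(x',\cdot)$.

For a finite subtree $S\subset T$, let $\nu_S$ be the law on $X^S$ of the Markov chain with marginals $\pi$ and transitions $K$.
It does not depend on a choice of root.
A \emph{strip} over $S$ is a triple $w=(z,z',C)$, where $z,z'\in X^S$ and $C\subset S$ is a subtree.
Given a root $o\in S$, we define a law $P_{a,S,o}$ on strips as follows.
Put $o$ in $C$ and draw $(z_o,z'_o)$ from $\mu_a$.
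Then move away from $o$, passing from a vertex $u$ to a child $v$ by these rules.
\begin{itemize}
\item If $u\notin C$, then $v\notin C$, and $z_v,z'_v$ are drawn independently from $K(z_u,\cdot)$ and $K(z'_u,\cdot)$.
\item If $u\in C$, then we get $(z_v,z'_v)=(y,y')$ and $v\in C$ with probability $\Theta_{z_u,z'_u}(y,y')$. We get $(z_v,z'_v)=(y,y')$ and $v\notin C$ with probability $\Theta'_{z_u,z'_u}(y,y')$.
\end{itemize}
These laws have rational values.
They are compatible with translations and with restriction to subtrees containing $o$.

\begin{lemma}\label{lem:strips}
\leavevmode
\begin{enumerate}
\item Under $P_{a,S,o}$, both $z$ and $z'$ have law $\nu_S$.
\item Conditionally on $z$, and also conditionally on $z'$, the event $u\in C$ has probability at most $r^{\operatorname{dist}(o,u)}$.
\item If $o,o'\in S$ are adjacent, then $P_{a,S,o}$ and $P_{a,S,o'}$ agree on every strip with $o,o'\in C$. These strips have total mass at least $1-\eta$.
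\end{enumerate}
\end{lemma}
\begin{proof}
Fix $z$, and sum over $z'_v$ and over the membership of $v$ in $C$, starting at the leaves.
The edge from a vertex $u_1$ to its child $v$ contributes $K(z_{u_1},z_v)$, whatever the other variables are.
If we require $v\in C$, it contributes at most $rK(z_{u_1},z_v)$.
The root contributes $\pi(z_o)$.
This proves (1) and (2) for $z$, and the argument for $z'$ is the same.

For (3), note that for either root the probability of such a strip is the $\theta_{ab}$-mass of its square over the edge $\{o,o'\}$, multiplied by the probabilities of the steps leading away from this edge.
\end{proof}

Fix $R\geq1$ with $2|A|r^R\leq1/2$.
We only use subtrees $S$ contained in the ball of radius $R+1$ about the root.
The integer $n$ will tend to infinity through multiples of a common denominator of the corresponding laws $P_{a,S,o}$.
Implied constants may depend on everything except $n$.

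\begin{definition}
A \emph{configuration} $\omega$ over $(S,o)$ consists of a map $z\colon[n]\to X^S$, permutations $\alpha_a\in\Sym(n)$ for $a\in A$, and subtrees $C_a(i)\subset S$ for $a\in A$ and $i\in[n]$.
Its strips are
\[
w_a(i)=(z(i),z(\alpha_ai),C_a(i)).
\]
We write $\cE_n(S,o)$ for the set of configurations in which, for every $a$ and $w$, we have $w_a(i)=w$ for exactly $nP_{a,S,o}(w)$ indices $i$.
The distance $d(\omega,\omega')$ is the number of $i$ at which one of $\alpha_a(i)$ and $w_a(i)$ differs for some $a$.
For $u\in S$, we write $H_u(\omega)$ for the graph on $[n]$ with an edge from $i$ to $\alpha_ai$ for each pair $(a,i)$ such that $u\in C_a(i)$.
\end{definition}

Abbreviate $\nu=\nu_S$ and $P_a=P_{a,S,o}$.
Choosing first $z$, then the maps $w_a$ and then the permutations, we find from Lemma \ref{lem:strips}(1) that
\[
|\cE_n(S,o)|=n!\,\prod_{z\in X^S}\bigl((n\nu(z))!\bigr)^{2|A|-1}\Big/\prod_{a,w}(nP_a(w))! .
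\]
To any configuration whose strips have positive probability we attach the weight
\[
W_S(\omega)=\prod_i\nu(z(i))\prod_{a,i}\frac{P_a(w_a(i))}{\nu(z(i))\,\nu(z(\alpha_ai))}.
\]
It takes a constant value $W_S$ on $\cE_n(S,o)$, and Stirling's formula gives
\begin{equation}\label{eq:count}
|\cE_n(S,o)|\,W_S=(n!)^{|A|}e^{O(\log n)}.
\end{equation}

\begin{lemma}\label{lem:conc}
There is $c>0$ such that every $1$-Lipschitz function on $\cE_n(S,o)$ deviates from its mean by more than $tn$ with probability at most $2e^{-ct^2n}$.
\end{lemma}
\begin{proof}
Fix a configuration $(z,\alpha_a,w_a)$ in $\cE_n(S,o)$, and let $H\subset\Sym(n)$ be the stabilizer of $z$.
It is a product of symmetric groups.
Send $(g,(h_a,h'_a)_a)\in\Sym(n)\times H^{2|A|}$ to the configuration
\[
(zg^{-1},\ gh'_a\alpha_ah_a^{-1}g^{-1},\ w_ah_a^{-1}g^{-1}).
\]
The group $\Sym(n)$ is transitive on the possible maps $z$, and $H^{2|A|}$ is transitive on the configurations with the given $z$.
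So this map preserves uniform measures.
Multiplying one coordinate by a transposition moves the image by a bounded distance.
The claim is now Maurey's inequality \cite{Mau79}, that is, Azuma's inequality for the martingale which reveals the $O(n)$ values of these permutations one at a time.
\end{proof}

\begin{lemma}\label{lem:forest}
If $\operatorname{dist}(o,u)=R$, then the mean of $b_1(H_u(\omega))$ over $\cE_n(S,o)$ is $o(n)$.
\end{lemma}
\begin{proof}
Fix $k$, and explore the ball of radius $k$ about a given $i\in[n]$ along the permutations $\alpha_a^{\pm1}$, one edge at a time.
Since only boundedly many edges are revealed, the strip on each new edge has conditional law $P_a$ given the label of the known endpoint, up to an error $O(1/n)$.
The other endpoint is a new vertex with probability $1-O(1/n)$.
So the ball is a tree with probability $1-o(1)$.
By Lemma \ref{lem:strips}(2), the path from $i$ spelled by a given reduced word of length $k$ lies in $H_u$ with probability at most $r^{Rk}+o(1)$.
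There are at most $(2|A|)^k$ such words.
Hence the component of $i$ in $H_u$ is a tree with probability at least $1-2^{-k}-o(1)$.
The lemma follows, because $k$ is arbitrary and $b_1(H_u)$ is at most $|A|$ times the number of vertices in components which are not trees.
\end{proof}

The next lemma says that the coordinates beyond distance $R$ are invisible.

\begin{lemma}\label{lem:enlarge}
Let $S_0$ be the ball of radius $R$ about $o$, and let $S\supset S_0$ be contained in the ball of radius $R+1$.
There is a coupling of uniform configurations $\omega_0\in\cE_n(S_0,o)$ and $\omega\in\cE_n(S,o)$ with $\E\,d(\omega_0,\res\omega)=o(n)$, where $\res$ denotes restriction to $S_0$.
\end{lemma}
\begin{proof}
Fix $\omega_0\in\cE_n(S_0,o)$.
Let us sum $W_S(\omega)/W_{S_0}$ over all extensions $\omega$ of $\omega_0$ whose strips have positive probability, imposing no condition on frequencies.
The sum is a product of factors $Z_v$ indexed by $v\in S\setminus S_0$.
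If $u$ is the parent of $v$, then
\[
Z_v=\sum_{y}\ \prod_iK_i(y_i)\prod_{e=(i,j)\in H_u(\omega_0)}\frac{J_e(y_i,y_j)}{K_i(y_i)K_j(y_j)}.
\]
Here $K_i=K(z(i)_u,\cdot)$, each $y_i$ runs over the support of $K_i$, and $J_e=J_{z(i)_u,z(j)_u}$ is formed with the generator $a$ of the edge $e$.
Edges outside $H_u$ contribute $1$, by the first rule in the definition of $P_a$.

Since $J_e$ has marginals $K_i$ and $K_j$, summing over the variable at a leaf of $H_u$ removes this leaf together with its edge.
So $Z_v=1$ if $H_u$ is a forest.
Each edge factor is bounded by a constant $L\geq1$.
Using this bound on the edges outside a spanning forest, we get $Z_v\leq L^{b_1(H_u)}$ in general.
Let $\beta(\omega_0)$ be the sum of these exponents over all $v$.
Then $\omega_0$ has at most $L^{\beta(\omega_0)}W_{S_0}/W_S$ preimages in $\cE_n(S,o)$.
Write $\mathbf P$ for the uniform measure on $\cE_n(S_0,o)$ and $\mathbf Q$ for the image of the uniform measure under $\res$.
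By \eqref{eq:count},
\[
\mathbf Q(\omega_0)\leq n^{O(1)}L^{\beta(\omega_0)}\,\mathbf P(\omega_0).
\]
Let $f$ be $1$-Lipschitz with $\mathbf P$-mean zero, so that $|f|\leq n$.
For $t,t'>0$, Lemma \ref{lem:conc} gives
\[
\mathbf Q(f>tn)\leq\mathbf Q(\beta>t'n)+n^{O(1)}L^{t'n}e^{-ct^2n}.
\]
Given $t$, choose $t'$ with $t'\log L<ct^2$.
By Lemma \ref{lem:forest} the right hand side tends to zero, and it does not depend on $f$.
Hence $\sup_f\int f\,d\mathbf Q=o(n)$.
Kantorovich duality gives a coupling of $\mathbf P$ and $\mathbf Q$ with expected distance $o(n)$, which we lift along $\res$.
\end{proof}

\begin{lemma}\label{lem:reroot}
Let $o,o'\in S$ be adjacent.
There is a coupling of uniform configurations in $\cE_n(S,o)$ and $\cE_n(S,o')$ in which the two maps $z$ are equal and, for each $a$, the two permutations $\alpha_a$ agree on at least $(1-\eta)n$ indices.
\end{lemma}
\begin{proof}
From a configuration retain the map $z$, the set of pairs $(a,i)$ with $o,o'\in C_a(i)$, and the values $\alpha_a(i)$ and $w_a(i)$ on these pairs.
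By Lemma \ref{lem:strips}(3), the frequency conditions on such a partial configuration are the same for both roots.
For each $a$, these conditions fix the number of vertices of each label that lack an outgoing edge, and the number that lack an incoming edge.
By Lemma \ref{lem:strips}(1), these numbers match the strips which remain to be placed, for either root.
So for either root, all partial configurations have the same positive number of completions.
Choose a uniform partial configuration and complete it uniformly in both ways.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:assemble}]
Let $S_0$ be the ball of radius $R$ about $1\in T$, and put $\cE=\cE_n(S_0,1)$.
For $b\in B$ put $S=S_0\cup bS_0$.
This lies in the balls of radius $R+1$ about both $1$ and $b$.
Composing the couplings of Lemmas \ref{lem:enlarge}, \ref{lem:reroot} and \ref{lem:enlarge} in this order, we couple the uniform measures on
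\[
\cE_n(S_0,1),\qquad\cE_n(S,1),\qquad\cE_n(S,b),\qquad\cE_n(bS_0,b).
\]
Translation by $b^{-1}$ identifies the last set with $\cE$.
We obtain a random pair $(\omega,\omega')\in\cE^2$ with uniform marginals, which has the following properties for an independent uniform $i\in[n]$.
The law of $(z^\omega(i)_1,z^{\omega'}(i)_1)$ is within $o(1)$ of $\mu_b$, and for each $a$ we have $\alpha_a^\omega(i)=\alpha_a^{\omega'}(i)$ with probability at least $1-\eta-o(1)$.

Fix a large $n$, and perturb these couplings slightly so that their values are rational.
For a sufficiently divisible $k$, there are then permutations $\beta_b$ of $\Omega=\cE\times[k]$ such that for uniform $\omega\in\Omega$, the image of $(\omega,\beta_b\omega)$ in $\cE^2$ has the law of the coupling attached to $b$.
On $V=\Omega\times[n]$ put
\[
a(\omega,i)=(\omega,\alpha_a^\omega i),\qquad b(\omega,i)=(\beta_b\omega,i),\qquad x(\omega,i)=z^\omega(i)_1 .
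\]
The law of $(x(v),x(av))$ is exactly $\mu_a$.
The remaining claims are the two properties of the couplings.
\end{proof}

\section{Finite models for \texorpdfstring{$G/\Gamma$}{G/Gamma}}
Let $G=G_1\times G_2$ be a product of locally compact second countable groups, and let $\Gamma\subset G$ be a lattice.
Let $Y=G/\Gamma$, with its invariant probability measure $m$.
Let $A\subset G_1$ and $B\subset G_2$ be non-empty finite subsets.

\begin{theorem}\label{thm:models}
There are finite sets $V_n$ with actions of $F(A)*F(B)$, and maps $\varphi_n\colon V_n\to Y$, such that for a random $v\in V_n$:
\begin{enumerate}
\item for $s\in A\sqcup B$, the law of $(\varphi_n(v),\varphi_n(sv))$ converges weakly to the law of $(y,sy)$, where $y$ has law $m$;
\item for $a\in A$ and $b\in B$, the probability that $abv=bav$ tends to $1$.
\end{enumerate}
\end{theorem}
\begin{proof}
We construct square systems by adding noise on two scales.
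Fix $\delta>0$.
For $a\in A$ let $g_a$ be a random element of $G_1$ with absolutely continuous law supported near $a$.
Choose $h_b\in G_2$ for $b\in B$ in the same way.
Let $k_{ij}=(k'_{ij},k''_{ij})\in G_1\times G_2$ be four identically distributed random elements, whose two components are independent, absolutely continuous and supported near the identity.
Let $y$ have law $m$, and take all these variables independent.
Translations are continuous on $L^1$.
So we can take the support of the $k_{ij}$ so small that multiplying $g_a^{\pm1}$ or $h_b^{\pm1}$ on both sides by components of elements of this support, or by their inverses, changes its law by at most $\delta$.

Consider the random square
\[
y_{ij}=k_{ij}\,g_a^i\,h_b^j\,y,\qquad i,j\in\{0,1\}.
\]
Since $G_1$ and $G_2$ commute and preserve $m$, its two horizontal sides have a common law $\tilde\mu_a$ which does not depend on $b$.
Similarly its vertical sides have a common law $\tilde\mu_b$.
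These laws have marginals $m$ and are absolutely continuous with respect to $m\otimes m$.
Let $f_a,f_b$ be their densities.

The corner at $(0,0)$ is $(y_{00},\xi y_{00},\zeta y_{00})$, where $y_{00}$ has law $m$ and is independent of the pair
\[
\xi=\bigl(k'_{10}\,g_a\,{k'_{00}}^{-1},\ k''_{10}{k''_{00}}^{-1}\bigr),
\qquad
\zeta=\bigl(k'_{01}{k'_{00}}^{-1},\ k''_{01}\,h_b\,{k''_{00}}^{-1}\bigr).
\]
Conditioning on the $k_{ij}$, we see that the law of $(\xi,\zeta)$ is within $2\delta$ of the law of the pair
\[
\bigl(g_a,\ k''_{10}{k''_{00}}^{-1}\bigr),\qquad\bigl(k'_{01}{k'_{00}}^{-1},\ h_b\bigr),
\]
whose two members are independent.
So the law of $(\xi,\zeta)$ is within $6\delta$ of the product of its marginals.
Hence the law of the corner is within $6\delta$ of the measure with density $f_a(y_{00},y_{10})f_b(y_{00},y_{01})$.
The other three corners are treated in the same way, with $g_a$ or $h_b$ inverted.

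Choose an increasing sequence of finite Borel partitions of $Y$ in which the diameter of the cell of each point tends to zero.
Let $X$ be the set of cells of positive measure of one of them.
Let $\pi,\mu_s,\theta^0_{ab}$ be the images of $m$, of $\tilde\mu_s$ and of the law of the square.
By martingale convergence, far enough along the sequence each $f_s$ is within $\delta$ in $L^1$ of its average over products of cells.
The densities and their averages integrate to $1$ in each variable separately, so averaging both factors changes the corner density by at most $2\delta$.
Thus each corner marginal $\theta^{0,ij}_{ab}$ of $\theta^0_{ab}$ is within $8\delta$ of $\iota^{ij}_{ab}$.
Put
\[
\theta_{ab}=(1-2\delta)\,\theta^0_{ab}\cdot\min\Bigl(1,\ \min_{i,j}\iota^{ij}_{ab}/\theta^{0,ij}_{ab}\Bigr).
\]
Its corner marginals are at most $(1-2\delta)\iota^{ij}_{ab}$, and its mass is at least $1-34\delta$.
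The conditions on the marginals of the $\mu_s$ are linear with rational coefficients.
So we can move all data slightly to rational ones with the same supports, and obtain a $35\delta$-square system with $r=1-\delta$.

Apply Theorem \ref{thm:assemble}, choose a point in each cell, and let $\varphi(v)$ be the point chosen in $x(v)$.
Now let $\delta$ tend to zero, let the supports of the noise shrink to points, and take the partitions sufficiently fine and the rational perturbations sufficiently small.
The resulting sequence satisfies (1) and (2).
\end{proof}

\begin{corollary}\label{cor:embed}
There are a matrix ultraproduct $\cM$, a normal trace-preserving embedding $L^\infty(Y)\subset\cM$ and a homomorphism $u\colon F(A)\times F(B)\to U(\cM)$ such that $u_\lambda^*fu_\lambda=f\circ\lambda$ for all $f\in L^\infty(Y)$.
\end{corollary}
\begin{proof}
Let $\cM$ be the ultraproduct of the algebras $M_{|V_n|}$, and let $u_s$ be the class of the permutation matrices of $s$.
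By Theorem \ref{thm:models}(2), $u_a$ and $u_b$ commute.
Send a bounded continuous function $f$ to the class of the diagonal matrices $f\circ\varphi_n$.
By Theorem \ref{thm:models}(1), this $*$-homomorphism preserves traces and satisfies the covariance relation.
It therefore extends to $L^\infty(Y)$ with the same properties.
\end{proof}

\section{General non-lifting results}\label{sec:general}
We keep the notation of the previous section.
Assume that $\Lambda_i\subset G_i$ are discrete free subgroups of finite rank at least two, and put $\Lambda=\Lambda_1\times\Lambda_2$.
Let $\varepsilon=10^{-5}$.

Choose a Borel set $D$ with $G=\bigsqcup_{\gamma\in\Gamma}D\gamma$.
We identify $D$ with $Y$ and normalize Haar measure accordingly.
For $\lambda\in\Lambda$ and $y\in D$ write
\[
\lambda y=(\lambda\cdot y)\,c(\lambda,y),\qquad\lambda\cdot y\in D,\quad c(\lambda,y)\in\Gamma.
\]
Choose a compact set $D_0\subset D$ of measure at least $1-\varepsilon$.
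The set $\Lambda\cap D_0D_0^{-1}$ is finite.
Free groups are residually finite, so after replacing each $\Lambda_i$ by a subgroup of finite index we may assume that this set is $\{1\}$.
There is then a Borel set $D'\supset D_0$ with $G=\bigsqcup_{\lambda\in\Lambda}\lambda D'$.

Apply Corollary \ref{cor:embed} to bases $A$ of $\Lambda_1$ and $B$ of $\Lambda_2$.
In $L^\infty(Y)\subset\cM$ consider the projections
\[
q=1_{D_0},\qquad e_\gamma=1_{\{y\,:\,y\gamma\in D'\}},\qquad p_{\lambda,\gamma}=1_{\{y\,:\,c(\lambda,y)=\gamma\}}.
\]
We have $q\leq e_1$ and $\sum_\gamma p_{\lambda,\gamma}=1$.
The cocycle identity for $c$ reads
\begin{equation}\label{eq:cocycle}
p_{\lambda'\lambda,g}=\sum_{\gamma'\gamma=g}p_{\lambda,\gamma}\,u_\lambda^*p_{\lambda',\gamma'}u_\lambda .
\end{equation}

Let $\Sigma$ consist of two elements of $A$ and two elements of $B$.
Let $\sigma_\ell$ be given by Theorem \ref{thm:gap} on $\Sigma$, and let it be trivial on the other basis elements.
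For $\lambda=(\lambda_1,\lambda_2)$ put $\sigma_\ell(\lambda)=\sigma_\ell(\lambda_1)\sigma_\ell(\lambda_2)$.
Then
\begin{equation}\label{eq:asym}
\|\sigma_\ell(\lambda')\sigma_\ell(\lambda)-\sigma_\ell(\lambda'\lambda)\|\to0\qquad\text{as }\ell\to\infty.
\end{equation}

We now induce $\sigma_\ell$ to $\Gamma$.
Put $\cN_\ell=\cM\otimes M_{d_\ell}$ and
\[
P=\sum_\gamma E_{\gamma,\gamma}\otimes e_\gamma,\qquad
\widetilde\cN_\ell=P\bigl(B(L^2(\Gamma))\,\bar\otimes\,\cN_\ell\bigr)P,
\]
where the $E_{\gamma',\gamma}$ are matrix units.
For $g\in\Gamma$ define
\begin{equation}\label{eq:induced}
\Pi_\ell(g)=\sum_{\gamma,\gamma',\lambda}E_{\gamma',\gamma}\otimes e_{\gamma'}\,u_\lambda\,p_{\lambda,\gamma'g\gamma^{-1}}\,e_\gamma\otimes\sigma_\ell(\lambda).
\end{equation}
This formula describes the action of $\Gamma$ on $\Lambda\backslash G\cong D'$.
Indeed, for a point $y\gamma\in D'$ there is a unique $\lambda$ with $\lambda y\gamma g^{-1}\in D'$, and this element equals $(\lambda\cdot y)\gamma'$, where $c(\lambda,y)=\gamma'g\gamma^{-1}$.
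So the terms of \eqref{eq:induced} are partial isometries whose initial projections partition $P$, as do their final projections.
Thus $\Pi_\ell(g)$ is a unitary in $\widetilde\cN_\ell$.
When two elements of $\Gamma$ act in succession, the corresponding elements $\lambda$ multiply.
Hence \eqref{eq:induced} defines a representation of $\Gamma$ whenever $\sigma_\ell$ is replaced by a representation of $\Lambda$ commuting with $\cM$.

We will use the contractions
\[
\psi_\ell(g)=q\,\Pi_\ell(g)_{1,1}\,q+(1-q)
=\sum_\lambda q\,u_\lambda\,p_{\lambda,g}\,q\otimes\sigma_\ell(\lambda)+(1-q)\ \in\cN_\ell .
\]
The series converges in $\|\cdot\|_2$, uniformly in $\ell$.
Fix a finite set $\Gamma_0\subset\Gamma$ with $\sum_{\gamma\notin\Gamma_0}\tau(p_{s,\gamma})\leq\varepsilon$ for all $s\in\Sigma$.

\begin{proposition}\label{prop:far}
For no $\ell\geq5$ is there a ucp map $\Phi\colon C^*(\Gamma)\to\cN_\ell$ with $\|\Phi(g)-\psi_\ell(g)\|_2\leq\varepsilon/|\Gamma_0|$ for all $g\in\Gamma_0$.
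\end{proposition}
\begin{proof}
Suppose that $\Phi$ exists.
Let $\cK$ be its Stinespring space, the separated completion of $\C[\Gamma]\otimes L^2(\cN_\ell)$ for the form
\[
\langle g\otimes x,h\otimes x'\rangle=\langle\Phi(h^{-1}g)x,x'\rangle.
\]
It carries a unitary representation $\rho_0$ of $\Gamma$ and a commuting normal right action of $\cN_\ell$.
The vector $\xi=1\otimes1$ satisfies $\langle\rho_0(g)\xi x,\xi\rangle=\tau(\Phi(g)x)$, and in particular $\langle\xi x,\xi\rangle=\tau(x)$.
Put
\[
\rho(\lambda)\eta=\sum_\gamma\rho_0(\gamma)\,\eta\,p_{\lambda,\gamma}u_\lambda^* .
\]
These operators are unitary, they form a representation of $\Lambda$ by \eqref{eq:cocycle}, and they commute with the right action of $M_{d_\ell}$.

Let $s\in\Sigma$ and $v_s=u_s\otimes\sigma_\ell(s)$.
Then
\[
t_s:=\langle\rho(s)\xi,\xi\sigma_\ell(s)\rangle=\sum_\gamma\tau(\Phi(\gamma)p_{s,\gamma}v_s^*).
\]
The term of index $\gamma$ is bounded by $\tau(p_{s,\gamma})$, and the same holds with $\psi_\ell$ in place of $\Phi$.
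So replacing $\Phi$ by $\psi_\ell$ changes the sum by at most $3\varepsilon$.

We compute the sum for $\psi_\ell$.
The summand $1-q$ contributes $\tau((1-q)v_s^*)$, which has modulus at most $\varepsilon$.
For the other summand $\psi'(\gamma)=q\Pi_\ell(\gamma)_{1,1}q$, put $q_s=q\,u_s^*qu_s$.
The projection $p_{s,\gamma}q_s$ is the initial projection of the term $\lambda=s$ of $\psi'(\gamma)$, so $\psi'(\gamma)p_{s,\gamma}q_s=v_sp_{s,\gamma}q_s$.
Since $\psi'(\gamma)=q\psi'(\gamma)q$, we get
\[
\sum_\gamma\tau(\psi'(\gamma)p_{s,\gamma}v_s^*)
=\sum_\gamma\tau(\psi'(\gamma)p_{s,\gamma}q_sv_s^*)
=\tau(q_s)\geq1-2\varepsilon .
\]
Thus $\operatorname{Re}t_s\geq1-6\varepsilon$, and $\|\rho(s)\xi-\xi\sigma_\ell(s)\|^2\leq12\varepsilon<64^{-2}$ for all $s\in\Sigma$.
This contradicts Theorem \ref{thm:gap}(2) for the restriction of $\rho$ to the subgroup generated by $\Sigma$.
\end{proof}

\begin{theorem}\label{thm:llp}
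If $G_1$ and $G_2$ each contain a discrete non-abelian free subgroup, then $\Gamma$ does not have the LLP.
\end{theorem}
\begin{proof}
Passing to subgroups of rank two, we are in the situation above.
Let $\cN$ be the tracial ultraproduct of the $\cN_\ell$.
By \eqref{eq:asym}, the $\sigma_\ell$ define a representation of $\Lambda$ in $\cN$ which commutes with $\cM$.
Inserting it in \eqref{eq:induced} gives a representation of $\Gamma$.
The map $g\mapsto(\psi_\ell(g))_\ell$ is the direct sum of a compression of this representation and a trivial representation.
So it extends to a ucp map $\psi\colon C^*(\Gamma)\to\cN$.

The algebra $\cN$ is a quotient of $\prod_\ell\cN_\ell$, which is a quotient of the injective von Neumann algebra
\[
\mathcal R=\prod_{\ell,n}M_{|V_n|}\otimes M_{d_\ell}.
\]
If $\Gamma$ has the LLP, then $\psi$ admits a ucp lift to $\mathcal R$ on the operator system generated by $\Gamma_0$.
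By Arveson's extension theorem, this lift extends to a ucp map $C^*(\Gamma)\to\mathcal R$.
Its images $\Phi_\ell\colon C^*(\Gamma)\to\cN_\ell$ satisfy $\lim_{\mathcal U}\|\Phi_\ell(g)-\psi_\ell(g)\|_2=0$ for $g\in\Gamma_0$.
This contradicts Proposition \ref{prop:far}.
\end{proof}

\section{The case of free lattices}
If $\Lambda$ has finite covolume, the induced maps $\Pi_\ell$ can themselves be approximated by matrices.
We first restate stability in a suitable form.

\begin{lemma}\label{lem:epsdelta}
Assume that $\Gamma$ is very flexibly HS-stable.
For every finite $\Gamma_0\subset\Gamma$ and every $t>0$, there are a finite $\Gamma_1\subset\Gamma$ and $\delta>0$ with the following property.
Let $\cN$ be a matrix ultraproduct, and let $\Pi\colon\Gamma\to U(\cN)$ satisfy $\|\Pi(gh)-\Pi(g)\Pi(h)\|_2<\delta$ for $g,h\in\Gamma_1$.
Then there is a ucp map $\Psi\colon C^*(\Gamma)\to\cN$ with $\|\Psi(g)-\Pi(g)\|_2\leq t$ for $g\in\Gamma_0$.
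\end{lemma}
\begin{proof}
Consider first matrix algebras in place of $\cN$.
If no pair $(\Gamma_1,\delta)$ works for all of them, then a sequence of counterexamples is an asymptotic representation which stays away from all ucp maps.
This contradicts stability, since compressions of representations are ucp.
For an ultraproduct, lift each $\Pi(g)$ to a sequence of unitary matrices, apply the matrix case in $\mathcal U$-almost every coordinate, and pass to the limit.
\end{proof}

\begin{theorem}\label{thm:stab}
If $G_1$ and $G_2$ each contain a lattice which is free of finite rank at least two, then $\Gamma$ is not very flexibly HS-stable.
\end{theorem}
\begin{proof}
Take these lattices as the $\Lambda_i$ in Section \ref{sec:general}.
The projection $P$ has trace $\sum_\gamma\tau(e_\gamma)=\operatorname{vol}(D')$, which is now finite.
As $\cN_\ell$ is a factor, $P$ is equivalent to a projection in $M_k\otimes\cN_\ell$ for any integer $k\geq\operatorname{vol}(D')$.
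Projections in an ultraproduct lift to sequences of projections, so $\widetilde\cN_\ell$ with its normalized trace is a matrix ultraproduct.

The element $\Pi_\ell(g)\Pi_\ell(h)-\Pi_\ell(gh)$ is a sum of partial isometries tensored with matrices $\sigma_\ell(\lambda')\sigma_\ell(\lambda)-\sigma_\ell(\lambda'\lambda)$.
The partial isometries do not depend on $\ell$, and their initial projections partition $P$.
By \eqref{eq:asym} and dominated convergence, this element tends to zero in $\|\cdot\|_2$.

Suppose that $\Gamma$ is very flexibly HS-stable, and let $t=\varepsilon|\Gamma_0|^{-1}\operatorname{vol}(D')^{-1/2}$.
For large $\ell$, Lemma \ref{lem:epsdelta} gives a ucp map $\Psi\colon C^*(\Gamma)\to\widetilde\cN_\ell$ which is within $t$ of $\Pi_\ell$ on $\Gamma_0$.
Then $\Phi(g)=q\Psi(g)_{1,1}q+(1-q)$ defines a ucp map to $\cN_\ell$ which is within $\varepsilon/|\Gamma_0|$ of $\psi_\ell$ on $\Gamma_0$.
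This contradicts Proposition \ref{prop:far}.
\end{proof}

\section{Application to arithmetic groups}
The group of rational points of an isotropic semisimple group over a local field contains a discrete non-abelian free subgroup, by the usual ping-pong argument.
Theorem \ref{thm:llp} therefore gives the following.

\begin{corollary}\label{cor:arith}
Let $G$ be a finite product of semisimple groups over local fields, at least two of which are non-compact.
Then no lattice in $G$ has the LLP.
In particular, let $\mathbf G$ be a semisimple group over a global field, and let $S$ be a finite set of places containing the archimedean ones.
If $\mathbf G$ is isotropic at two or more places of $S$, then its $S$-arithmetic subgroups fail the LLP.
\end{corollary}

\begin{corollary}\label{cor:examples}
The following groups fail the LLP and are not very flexibly HS-stable:
\begin{enumerate}
\item $\SL_2(\Z[1/p])$, for every prime $p$;
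\item all lattices in $\SL_2(\R)\times\SL_2(\R)$, in particular the Hilbert modular groups of real quadratic fields;
\item all lattices in the product of the automorphism groups of two regular trees of finite degree at least three.
\end{enumerate}
\end{corollary}
\begin{proof}
By Theorems \ref{thm:llp} and \ref{thm:stab}, it suffices to exhibit free lattices in the factors.
In $\SL_2(\R)$, take a torsion-free subgroup of finite index of $\SL_2(\Z)$.
In $\SL_2(\Q_p)$, take a torsion-free subgroup of finite index in the norm one group of a $\Z[1/p]$-order of a definite quaternion algebra over $\Q$ which splits at $p$.
This is a cocompact lattice, and it is free by Ihara's theorem \cite[II.1.5]{Ser80}.
For a regular tree, take the fundamental group of a finite connected regular graph of the same degree.
\end{proof}

Recall that $\SL_2(\Z[1/2])$ is the amalgam of two copies of $\SL_2(\Z)$ over an Iwahori subgroup $I$ of index three \cite[II.1.4]{Ser80}.
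Question 1.4 of \cite{DV25} asks whether two finite-dimensional unitary representations of $\SL_2(\Z)$ which almost agree on generators of $I$ are close to two representations which agree on $I$.
Distances are measured in the normalized Hilbert--Schmidt norm, the bound is to be independent of the dimension, and the dimension may change by a small proportion.

\begin{corollary}\label{cor:dv}
The answer to \cite[Question 1.4]{DV25} is negative.
\end{corollary}
\begin{proof}
Consider an asymptotic representation of $\SL_2(\Z[1/2])$.
Finitely generated virtually free groups are HS-stable \cite{GS21}, so its restrictions to the two copies of $\SL_2(\Z)$ are asymptotically equal to genuine representations of the same dimension.
These agree asymptotically on $I$.
A positive answer would correct them to representations of the amalgam, so that $\SL_2(\Z[1/2])$ would be flexibly HS-stable.
This contradicts Corollary \ref{cor:examples}.
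\end{proof}

\end{document}
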